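\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sc}[1]{\mathcal{#1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\ee}{\mathbf{e}}

\title[Ill-posedness of the periodic mass critical NLS]{Ill-posedness of the periodic mass critical nonlinear Schr\"odinger equation in two dimensions}
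\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cubic NLS on $\T^2$, focusing or defocusing, is ill-posed in the critical space $L^2$.
The data-to-solution map was known to be neither $C^3$ (Kishimoto) nor locally uniformly continuous (Herr--Kwak) in this space.
We show that it has no continuous extension to any nonempty open subset of $L^2$, even with values in distributions.
In fact, each datum in a dense subset of $L^2$ gives rise to a continuum of solutions in $C_tL^2_x\cap L^4_{t,x}$, all of which are strong limits of smooth solutions.
The same holds on almost every rectangular torus.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the cubic nonlinear Schr\"odinger equation on $\T^2=\R^2/(2\pi\Z)^2$ at the scaling critical regularity:
\begin{equation}\label{NLS}
\left\{
\begin{array}{@{\,}r@{\;}l}
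i\p_tu+\Delta u&=\mu|u|^2u,\qquad (t,x)\in[0,T]\times\T^2,\quad \mu=\pm1,\\
u(0,x)&=u_0(x)\quad\in L^2(\T^2).
\end{array}
\right.
\end{equation}

The problem is locally well-posed in $H^s$ for $s>0$ (Bourgain~\cite{B93}) and ill-posed for $s<0$ (Christ, Colliander, Tao~\cite{CCT}).
On $\R^2$ it is locally well-posed also for $s=0$, with uniqueness in $C_tL^2_x\cap L^4_{t,x}$ \cite{CW}, and on $\R\times\T$ it is well-posed for small $L^2$ data \cite{TT}.
On $\T^2$ the $L^4$ Strichartz estimate behind these endpoint results fails \cite{TT,K}.
Its sharp substitute is the following.

\begin{thm}[Herr--Kwak {\cite[Theorem~1.1]{HK1}}]\label{thm:HK}
If $\hat\phi$ is supported in a finite set $S\subset\Z^2$ with $\#S\ge2$, then
\[ \|e^{it\Delta}\phi\|_{L^4([0,2\pi]\times\T^2)}\lec(\log\#S)^{1/4}\|\phi\|_{L^2(\T^2)}.\]
\end{thm}

Kishimoto~\cite[Corollary~1.3]{K} proved that \emph{if} the data-to-solution map extends continuously from smooth data to a ball of $L^2$ about the origin, then the extension is not $C^3$.
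Herr and Kwak~\cite{HK2}, who established global well-posedness for all $s>0$ (below the ground state mass if $\mu=-1$), showed that the map is not locally uniformly continuous in $L^2$.
These results exclude a proof by iteration, but they are compatible with well-posedness in $L^2$.

We show that well-posedness fails.
Put
\[ S_T:=C([0,T];L^2(\T^2))\cap L^4([0,T]\times\T^2).\]

\begin{thm}\label{thm:main}
Let $\mu=\pm1$, $0<T\le1$, $r>0$, and let $v$ be any smooth solution of the equation in \eqref{NLS} on $[0,T]$, for instance $v=0$.
There exist $u_0\in L^2(\T^2)$ and $\Sc{U}\subset S_T$ with the following properties.
\begin{enumerate}
\item Every $u\in\Sc{U}$ is a limit in $S_T$ of smooth solutions, and satisfies $u(0)=u_0$ and $\|u-v\|_{S_T}<r$.
In particular, $u$ solves \eqref{NLS} in the sense of distributions and conserves the mass.
\item For every $0<\tau\le T$, the restrictions to $[0,\tau]$ of the elements of $\Sc{U}$ form a set with the cardinality of the continuum.
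\end{enumerate}
\end{thm}

As a consequence, the continuity hypothesis in Kishimoto's result is never satisfied in two dimensions.

\begin{cor}\label{cor:main}
Let $T>0$ and let $O\subset L^2(\T^2)$ be open and nonempty.
There is no continuous map from $O$ to $\Sc{D}'((0,T)\times\T^2)$ which assigns to each smooth datum in $O$ its smooth solution.
\end{cor}

Indeed, take a smooth solution $v$ with $v(0)\in O$ and apply the theorem with $r$ so small that $u_0\in O$.
Every element of $\Sc{U}$ would have to agree with the image of $u_0$, contrary to (2).

We can also treat other flat tori.
Denote by $\Sc{L}$ the lattice of frequencies, that is, of those $k\in\R^2$ for which $e^{ik\cdot x}$ is defined on the torus.

\begin{thm}\label{thm:tori}
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold on every flat two dimensional torus such that
\begin{equation}\label{dc}
\inf\Big\{\big||e|^2-|e'|^2\big|+|e\cdot e'|\ :\ e,e'\in\Sc{L}\setminus\{0\}\Big\}=0.
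\end{equation}
In particular, they hold on $\R^2/(2\pi\Z\times2\pi\ga\Z)$ for every rational $\ga>0$ and for almost every $\ga>0$.
\end{thm}

This includes all the two dimensional tori treated in \cite{K}.
We do not settle the case of tori violating \eqref{dc}, such as $\ga=\sqrt2$, nor the quintic equation on $\T$.
For the latter, failure of $C^5$ regularity is proved in \cite{K}, and failure of uniform continuity is stated in \cite{DFGGL}.

Let us describe the mechanism.
Because of the logarithm in Theorem~\ref{thm:HK}, a packet of arbitrarily small mass, spread over a large grid of frequencies, can evolve arbitrarily fast.
We find such a packet which is exponentially unstable.
The packet is then coupled to a \emph{single} Fourier mode, with a strength independent of the size of the grid.
This uses one row and one column of frequencies, together with the fact that the tensor product of two free waves on $\T$ is a free wave on $\T^2$.
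The resulting system amplifies any signal in that mode.
The datum $u_0$ contains an infinite chain of such amplifiers, with summable masses and summable reaction times.
A tiny perturbation of the $n$-th amplifier travels down the chain, and its effect on the $j$-th does not disappear as $n\to\infty$.

Several ingredients have antecedents.
The rectangle geometry of resonances, the instability of a single rectangle, and approximation by a resonant system in $\ell^1$ appear in \cite{CKSTT}.
Hani~\cite{H} pasted together resonant configurations at separated frequencies.
Gaussians rotating at a logarithmically enhanced rate were found by Faou, Germain, Hani~\cite{FGH} and by Herr, Kwak~\cite[Theorem~1.5]{HK2}; our Lemma~\ref{lem:gauss} is a variant with residue classes.
The use of almost square sublattices comes from \cite{K}.
The design of a cascade out of simple components is in the spirit of Tao~\cite{T}, and non-uniqueness issuing from infinite frequency was obtained for fluid equations by Palasek~\cite{P} and Coiculescu, Palasek~\cite{CP}.
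For NLS, Christ~\cite{C} constructed non-unique generalized solutions on $\T$ in $H^s$, $s<0$.

The plan is as follows.
In Section~\ref{sec:res} we construct the amplifier in an auxiliary resonant system, and in Section~\ref{sec:embed} we show how to attach this system to a solution of NLS.
Section~\ref{sec:chain} follows a signal along a chain of amplifiers.
Theorems~\ref{thm:main} and \ref{thm:tori} are proved in Sections~\ref{sec:proof} and \ref{sec:tori}.

Throughout, $0<T\le1$, tori carry the probability measure, $\|\cdot\|$ is the $\ell^2$ norm, $\ee_k$ is the unit sequence supported at $k$, and $(a,b)^\perp=(-b,a)$.
Constants in $\lec$, $\sim$ and $O(\cdot)$ are absolute unless a dependence is indicated.

\section{The resonant system}\label{sec:res}

For sequences on $\Z^2$ define
\[ \Sc{T}(F_1,F_2,F_3)(k):=\sum_{\substack{k_1-k_2+k_3=k\\ (k_1-k_2)\cdot(k_3-k_2)=0}}F_1(k_1)\overline{F_2(k_2)}F_3(k_3),\qquad \Sc{T}(F):=\Sc{T}(F,F,F).\]
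The unknown of our system is $W=(f,g,F)\in\ell^1(\Z)\times\ell^1(\Z)\times\ell^1(\Z^2)$.
Given a continuous complex valued \emph{input} $z(t)$, the equations are
\begin{equation}\label{block}
\begin{split}
i\dot f_a&=2z\sum_bF_{ab}\bar g_b+2\sum_{a'\ne a}\sum_bF_{ab}\bar F_{a'b}f_{a'}-|f_a|^2f_a,\\
i\dot g_b&=2z\sum_aF_{ab}\bar f_a+2\sum_{b'\ne b}\sum_aF_{ab}\bar F_{ab'}g_{b'}-|g_b|^2g_b,\\
i\dot F_{ab}&=2\bar zf_ag_b+2f_a\sum_{a'\ne a}\bar f_{a'}F_{a'b}+2g_b\sum_{b'\ne b}\bar g_{b'}F_{ab'}\\
&\qquad+\Sc{T}(F)_{ab}-2\|F\|^2F_{ab}.
\end{split}
\end{equation}
We abbreviate them as $\dot W=\Sc{B}(z,W)$, and define the \emph{output} by
\[ G=G(W):=-2i\sum_{a,b}f_ag_b\bar F_{ab}.\]
For sequences on $\Z$ or $\Z^2$, put $\|F\|_{(L)}:=\|(1+|k|^2/L^2)F\|$.

\begin{lem}\label{lem:tri}
For $L\ge2$ and $i=1,2,3$, we have
\[ \|\Sc{T}(F_1,F_2,F_3)\|\lec(\log L)\|F_i\|\prod_{l\ne i}\|F_l\|_{(L)}.\]
\end{lem}

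\begin{proof}
Let $u_F=\sum F(k)e^{i(k\cdot x-|k|^2t)}$, a function on $\T^3$.
Suppose that $F$ is supported in $|k|\le R$, and split $F'$ into its restrictions $F'_Q$ to squares of side $R$.
The products $u_Fu_{F'_Q}$ have boundedly overlapping Fourier supports, so Theorem~\ref{thm:HK} gives $\|u_Fu_{F'}\|_{L^2}\lec(\log R)^{1/2}\|F\|\|F'\|$.
Decomposing a general $F$ with $R=L,2L,4L,\dots$, we get $\|u_Fu_{F'}\|_{L^2}\lec(\log L)^{1/2}\|F\|_{(L)}\|F'\|$.
Now apply the Cauchy--Schwarz inequality to $\langle\Sc{T}(F_1,F_2,F_3),F_4\rangle=\int u_{F_1}\bar u_{F_2}u_{F_3}\bar u_{F_4}$.
\end{proof}

Let $\psi(x):=(8/\pi)^{1/4}L^{-1/2}e^{-x^2/L^2}$.
Since $\psi^2$ has integral $2$ and total variation $O(1/L)$,
\begin{equation}\label{riemann}
\sum_{m\in\Z}\psi(x+2\rho m)^2=\rho^{-1}+O(1/L)\qquad(x\in\R,\ \rho>0).
\end{equation}
For $h=(h_{00},h_{10},h_{01},h_{11})\in\C^4$, regarded as a function on $\Z^2/2\Z^2$, define
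\begin{gather*}
(\Psi h)(k):=\Psi_0(k)h_k,\qquad \Psi_0(a,b):=\psi(a)\psi(b),\\
\Sc{C}(h)_k:=2|h|^2h_k+\big(h_k^2+h_{k+(1,1)}^2\big)\bar h_k+2h_{k+(1,0)}h_{k+(0,1)}\bar h_{k+(1,1)},
\end{gather*}
where $|h|$ is the norm in $\C^4$.

\begin{lem}\label{lem:gauss}
For $L\ge2$, we have $\big\|\Sc{T}(\Psi h)-\frac2\pi(\log L)\,\Psi\Sc{C}(h)\big\|\lec|h|^3$.
\end{lem}

\begin{proof}
Degenerate rectangles contribute $2\|F\|^2F-|F|^2F$ with $F=\Psi h$, which is $O(|h|^3)$.
The others are written uniquely as
\[ k_1=k+mv,\qquad k_3=k+m'v^\perp,\qquad k_2=k+mv+m'v^\perp,\]
where $m,m'\in\Z\setminus\{0\}$ and $v$ runs through the primitive vectors, one from each pair $\pm v$.
On a rectangle, $\Psi_0(k_1)\Psi_0(k_3)=\Psi_0(k)\Psi_0(k_2)$.
Their contribution at $k$ is therefore
\begin{equation}\label{rect}
\Psi_0(k)\sum_v\sum_{r,s\in\{0,1\}}S_{v}^{rs}(k)\,h_{k+rv}\bar h_{k+rv+sv^\perp}h_{k+sv^\perp},
\end{equation}
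where $S_v^{rs}(k)$ is the sum of $\Psi_0(k_2)^2$ over nonzero $m\equiv r$, $m'\equiv s$ (mod $2$).
As $\Psi_0$ is radial, this sum factorizes in the frame $v,v^\perp$, and \eqref{riemann} gives
\[ S_v^{rs}(k)=\big(|v|^{-1}+O(1/L)\big)\big(|v|^{-1}+O(1/L)\big).\]
If $|v|>\max\{L,2|k|\}$, then $|k_2|^2\ge|v|^2(m^2+m'^2)/4$, so that $S_v^{rs}(k)\lec L^{-2}e^{-|v|^2/L^2}$.
It follows that
\[ \sum_v\big|S_v^{rs}(k)-|v|^{-2}1_{|v|\le L}\big|\lec1+|k|^2/L^2 .\]
This error is acceptable, because $\|\Psi_0\|_{(L)}\lec1$.

By M\"obius inversion over odd divisors, each of the three nonzero classes modulo $2$ contains $\frac{\pi R^2}{4}\cdot\frac{8}{\pi^2}+O(R\log2R)$ primitive vectors of length at most $R$.
Taking one from each pair $\pm v$, we obtain $\sum_{|v|\le L}|v|^{-2}=\frac2\pi\log L+O(1)$ in each class.
It remains to sum the products of $h$ in \eqref{rect} over $r,s$.
For $k\equiv0$, each of the classes $v\equiv(1,0)$ and $v\equiv(0,1)$ gives
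\[ (|h_{00}|^2+|h_{10}|^2+|h_{01}|^2)h_{00}+h_{10}h_{01}\bar h_{11},\]
and $v\equiv(1,1)$ gives $(|h_{00}|^2+2|h_{11}|^2)h_{00}+h_{11}^2\bar h_{00}$.
The total is $\Sc{C}(h)_{00}$.
The other classes of $k$ follow by translating $h$.
\end{proof}

We can now construct the amplifier.
For $\la>0$ and an input $z$, set
\begin{equation}\label{XY}
\begin{gathered}
\nu:=\la+i(2\la+4\la^{-2}),\\
X(t):=\int_0^te^{\nu(t-s)}z(s)\,ds,\qquad Y(t):=\int_0^te^{\la(t-s)}|z(s)|\,ds.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:amp}
There is an absolute constant $C_0\ge1$ such that, for all sufficiently large $\la$ and all $0<\si\le\la^{-3}$, one can find a rapidly decreasing $W^0$ with the following property.
If $z\in C([0,T])$ and $|z|\le\si$, then the solution of \eqref{block} with $W(0)=W^0$ exists on $[0,T]$, is bounded in $\ell^1$ in terms of $\la,\si$, and satisfies
\begin{gather}
\|W\|+\langle\Sc{T}(F),F\rangle^{1/4}\lec\la^{-1},\label{amp0}\\
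|G|\lec\la^{-2}\si.\label{amp1}
\end{gather}
Moreover, at all times $t$ with $e^{C_0\la t}\le1/\si$,
\begin{gather}
|G|\lec\la^{-4}Y+\si^2,\label{amp2}\\
|G-2\la^{-4}X|\lec\la^{-4}\int_0^t|z|\,ds+\la^{-6}\si^{-1}Y^2+\si^2.\label{amp3}
\end{gather}
\end{prop}

\begin{proof}
Put $\e=1/\la$ and define $L$ by $\frac2\pi\log L=\la/(2\si^2)$.
In particular $1/L\le\si^2$.
We take
\[ f^0=g^0=\e\psi1_{2\Z+1},\qquad F^0=\si\Psi H^0,\qquad (H^0_{00},H^0_{10},H^0_{01},H^0_{11})=(0,1,i,0).\]

\emph{Step 1: a priori bounds.}
On a rectangle $|k|^2\le|k_1|^2+|k_3|^2$, so Lemma~\ref{lem:tri} shows that $\Sc{T}$ is a bounded trilinear map for the norm $\|\cdot\|_{(L)}$.
The other terms of \eqref{block} are handled by the Cauchy--Schwarz inequality and are $O((\|W\|^2+|z|^2)\|W\|_{(L)})$ in this norm.
Hence \eqref{block} is locally solvable in this norm, which controls the $\ell^1$ norm.

Pair the three equations with $f$, $g$, $F$, respectively.
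All terms without $z$ are real, so each of $\|f\|^2$, $\|g\|^2$, $\|F\|^2$ has derivative at most $4|z|\|f\|\|g\|\|F\|$.
By \eqref{riemann} and a continuity argument,
\[ \|f\|,\ \|g\|\le2\e,\qquad\|F\|\le2\si.\]
As long as $\|W\|_{(L)}\le L$, we also have
\begin{equation}\label{loc}
\|F\|_{(L^2)}\le\|F\|+L^{-2}\|F\|_{(L)}\le3\si.
\end{equation}
Lemma~\ref{lem:tri} with $L^2$ in place of $L$ then gives $\|\Sc{T}(F)\|_{(L)}\lec\la\|F\|_{(L)}$.
Thus $\|W\|_{(L)}\lec e^{C\la}$, which is much smaller than $L$.
The solution therefore exists on $[0,T]$ and satisfies \eqref{loc} there.
Since $\langle\Sc{T}(F),F\rangle\lec\la\si^2$, we obtain \eqref{amp0} and \eqref{amp1}.

\emph{Step 2: reduction to $\C^4$.}
We have $\|\dot f\|\lec\si^2+\|f\|_{\ell^\infty}^2\lec\si^2+\|f-f^0\|$, and likewise for $g$.
Hence $\|f-f^0\|+\|g-g^0\|\lec\si^2$.
In the equation for $F$ we may thus replace $f,g$ by $f^0,g^0$, drop the restrictions $a'\ne a$, $b'\ne b$, and delete the last term, at the cost of an error $O(\si^3)$ in $\ell^2$.
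Let $h$ solve
\begin{equation}\label{ode}
i\dot h_{rs}=\frac{\la}{2\si^2}\Sc{C}(h)_{rs}+2\e^2(r+s)h_{rs}+2\e^2rs\,\bar z,\qquad h(0)=\si H^0,
\end{equation}
where $r,s\in\{0,1\}$.
As $\langle\Sc{C}(h),h\rangle$ is real, $|h|\le2\si$.
By Lemma~\ref{lem:gauss} and \eqref{riemann}, $\Psi h$ solves the simplified equation for $F$ up to $O(\si^3)$.
Lemma~\ref{lem:tri} and \eqref{loc} give $\|\Sc{T}(F)-\Sc{T}(\Psi h)\|\lec\la\|F-\Psi h\|$.
By Gronwall's inequality, $\|F-\Psi h\|\lec\si^3e^{C_0\la t}$ with an absolute $C_0\ge1$.
Consequently
\begin{equation}\label{Gh}
G=-2i\e^2\bar h_{11}+O(\si^2)\qquad\text{if }e^{C_0\la t}\le1/\si.
\end{equation}

\emph{Step 3: the instability.}
Write $h=\si e^{-i\omega t}(H^0+H)$ with $\omega=2\la+2\e^2$, and write $(H_{10},H_{01})=p(1,i)+q(1,-i)$.
Note that $\Sc{C}(H^0)=4H^0$, $H(0)=0$ and $|H|\lec1$.
Up to errors $O(\la|H|^2)$, equation \eqref{ode} becomes
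\begin{gather*}
i\dot p=4\la\operatorname{Re}p,\qquad i\dot q=2\la q,\qquad \dot H_{00}=2i\e^2H_{00}+\la\bar H_{11},\\
\dot{\bar H}_{11}=2i\e^2\bar H_{11}+\la H_{00}+2i\e^2\si^{-1}e^{-i\omega t}z.
\end{gather*}
The propagator of this linear system has norm $O(e^{\la t})$.
Fix $t$, and put $y=\e^2\si^{-1}Y(t)$ and $D(\tau)=\sup_{s\le\tau}e^{\la(t-s)}|H(s)|$.
Duhamel's formula gives $D(\tau)\lec y+D(\tau)^2$ for $\tau\le t$.
If $y$ is below a small absolute constant, then $D(t)\lec y$ by continuity, and Duhamel's formula yields
\[ \bar H_{11}(t)=2i\e^2\si^{-1}\int_0^te^{2i\e^2(t-s)}\cosh(\la(t-s))e^{-i\omega s}z(s)\,ds+O(y^2).\]
By \eqref{Gh},
\[ G(t)=4\e^4\int_0^te^{i(2\la+4\e^2)(t-s)}\cosh(\la(t-s))z(s)\,ds+O(\e^2\si y^2+\si^2),\]
which implies \eqref{amp2} and \eqref{amp3}.
If $y\gtrsim1$, both estimates follow from \eqref{amp1} and $|X|\le Y$.
\end{proof}

Consecutive amplifiers will be joined by a single rectangle, which we call a \emph{link}.
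For $\rho>0$, let $\Sc{W}(\rho)$ be the set of Lipschitz functions $w:[0,T]\to\C$ with $|w(0)|+\|\dot w\|_{L^\infty}\le\rho$.
It is compact in $C([0,T])$.

\begin{lem}\label{lem:link}
Let $0\le\ka\le1/200$, $0<\si\le1$ and $W^0=(0,\,i\sqrt{\ka/2}\,\ee_0,\,\sqrt{\ka/2}\,\ee_{00})$.
Suppose that $w\in\Sc{W}(\si/4)$, $|z|\le1$ and $\ka^{1/2}|z|\le\si$.
Then the solution of
\[ W(t)=W^0+w(t)(\ee_0,0,0)+\int_0^t\Sc{B}(z,W)\,ds\]
exists on $[0,T]$ and satisfies $\|W\|_{\ell^1}\lec\si+\ka^{1/2}$, $|f_0|\le\si/3$, $|G|\le\ka\si$, and
\begin{equation}\label{link}
G=\ka f_0+O(\si^3),\qquad f_0=w-\ka\int_0^tz\,ds+O(\si^3).
\end{equation}
\end{lem}

\begin{proof}
Only $f_0,g_0,F_{00}$ are nonzero, and $|g_0|^2+|F_{00}|^2=\ka$ is conserved.
Put $P=2g_0\bar F_{00}$ and $D=|g_0|^2-|F_{00}|^2$.
Then $|P|\le\ka$, $P(0)=i\ka$, $D(0)=0$, $G=-iPf_0$, and
\[ \dot f_0=\dot w-i\bar Pz+i|f_0|^2f_0,\qquad|\dot D|\le4\ka|zf_0|,\qquad\dot P=iD(4z\bar f_0+P).\]
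Hence $|f_0|\le\si/4+\ka\|z\|_{L^\infty}\le\si/3$ and $|P-i\ka|\lec\ka\si\|z\|_{L^\infty}$.
All the claims follow.
\end{proof}

\section{Attaching the resonant system to a solution}\label{sec:embed}

Replacing $u$ by $\bar u$ if $\mu=-1$, we write the equation from now on as $i\p_tu+\mu\Delta u=|u|^2u$.
We denote the frequency lattice by $\Sc{L}$, so that $\Sc{L}=\Z^2$ until Section~\ref{sec:tori}.
For $c\in C([0,T];\ell^1(\Sc{L}))$ put
\begin{gather*}
Uc:=\sum_{k\in\Sc{L}}c_k(t)e^{i(k\cdot x-\mu|k|^2t)},\\
i\Sc{N}(t,c)_k:=\sum_{\substack{k_1-k_2+k_3=k\\ k_1\ne k_2,\ k_3\ne k_2}}e^{2i\mu t(k_1-k_2)\cdot(k_3-k_2)}c_{k_1}\bar c_{k_2}c_{k_3}-|c_k|^2c_k.
\end{gather*}
If $\dot c=\Sc{N}(t,c)$, then $\|c\|$ is constant and
\begin{equation}\label{gauge}
u=e^{-2it\|c(0)\|^2}Uc
\end{equation}
solves NLS.
This solution is bounded, so it is smooth if $c(0)$ is rapidly decreasing.

For the induction we also need forced solutions.
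We denote by $c[\phi,k,w]$ the solution in $C([0,T];\ell^1)$, if it exists, of
\[ c(t)=\phi+w(t)\ee_k+\int_0^t\Sc{N}(s,c)\,ds.\]
For constant $w$ there is no forcing, and the datum is $\phi+w\ee_k$.

Fix $k_*\in\Sc{L}$.
We label the entries $f_a$, $g_b$, $F_{ab}$ of $W$ by $(a,*)$, $(*,b)$, $(a,b)$, and call these indices \emph{new}.
The elements of $\Sc{L}$ are called \emph{old}, and $(*,*)$ stands for the old index $k_*$.
Let $\Sc{I}$ be the set of all indices.
Given $\al\in\Sc{I}$, we consider the coupled system for $V=(c,W)\in\ell^1(\Sc{I})$:
\begin{equation}\label{coupled}
\begin{gathered}
V(t)=V^0+w(t)\ee_\al+\int_0^t\Sc{M}(s,V)\,ds,\\
\Sc{M}(t,V):=\big(\Sc{N}(t,c)+G(W)\ee_{k_*},\ \Sc{B}(c_{k_*},W)\big).
\end{gathered}
\end{equation}
Both $\Sc{N}$ and $\Sc{M}$ are Lipschitz on bounded subsets of $\ell^1$, uniformly in $t$.
Thus, if either equation is solvable on $[0,T]$ for every $w\in\Sc{W}(\rho)$, then its solutions depend continuously on $w$ and form a compact subset of $C([0,T];\ell^1)$.

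The following lemma is the only arithmetic property of $\Sc{L}$ that we use.

\begin{lem}\label{lem:lattice}
For every $N\in\N$ there exist an additive map $\iota:\Z^2\to\Sc{L}$ and $R\ge N^2$ such that
\[ |\iota m\cdot\iota m'-R^2\,m\cdot m'|\le1/N,\qquad|\xi\cdot\iota m|\ge N\]
for all nonzero $m,m'\in\Z^2$ and $\xi\in\Sc{L}$ of length at most $N$.
\end{lem}

\begin{proof}[Proof for $\Sc{L}=\Z^2$]
Take $q=N^2+1$, $\iota m=N^2(qm+m^\perp)$ and $R=N^2\sqrt{q^2+1}$.
The integers $\xi\cdot m$ and $\xi\cdot m^\perp$ are not both zero, and $|\xi\cdot m^\perp|<q$.
\end{proof}

\begin{prop}\label{prop:embed}
Let $V^0$ be rapidly decreasing, and assume that \eqref{coupled} has a solution $V=(c,W)$ on $[0,T]$ for every $w\in\Sc{W}(\rho)$.
Let $\e>0$ and let $\Sc{E}\subset\Sc{L}$ be finite.
Then there exist a rapidly decreasing $\tilde\phi$ on $\Sc{L}$ and $\tilde k\in\Sc{L}$, with $\tilde k=\al$ if $\al$ is old, such that for every $w\in\Sc{W}(\rho)$ the solution $\tilde c=c[\tilde\phi,\tilde k,w]$ exists on $[0,T]$ and satisfies
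\begin{gather}
|\tilde c_{\tilde k}-V_\al|\le\e,\qquad|\tilde c_k-c_k|\le\e\quad(k\in\Sc{E}),\label{emb1}\\
\|U\tilde c-Uc\|_{S_T}\lec\e+\sup_t\big(\|W\|+\langle\Sc{T}(F),F\rangle^{1/4}\big).\label{emb2}
\end{gather}
\end{prop}

\begin{proof}
Let $\iota_n,R_n$ be given by Lemma~\ref{lem:lattice} with $N=n^4$.
For a new index $\al'=(a,b)$, put $k(\al')=k_*$ and $m_n(\al')=(n+a,\,n^3+b)$, where a coordinate is replaced by $0$ if its label is $*$.
For an old index, put $k(\al')=\al'$ and $m_n(\al')=0$.
Define
\[ \pi_n\al':=k(\al')+\iota_nm_n(\al')\in\Sc{L},\qquad\Pi_nV:=\sum_{\al'\in\Sc{I}}V_{\al'}\ee_{\pi_n\al'}.\]
The operator $\Pi_n$ has norm one on $\ell^1$ and preserves rapid decay.
On any fixed finite set, $\pi_n$ is injective for large $n$.
We claim that
\begin{equation}\label{avg}
\sup_{t\le T}\Big\|\int_0^t\big(\Sc{N}(s,\Pi_nV)-\Pi_n\Sc{M}(s,V)\big)\,ds\Big\|_{\ell^1}\to0\qquad(n\to\infty),
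\end{equation}
uniformly for $V$ in compact subsets of $C([0,T];\ell^1(\Sc{I}))$.

By the uniform Lipschitz bounds, it suffices to treat one $V$ supported in a fixed finite set.
The terms $-|V_{\al'}|^2V_{\al'}$ agree on the two sides.
The remaining terms of $\Sc{N}(s,\Pi_nV)$ correspond to triples of indices with $\al_1\ne\al_2$, $\al_3\ne\al_2$.
For such a triple put
\begin{align*}
\xi&=k(\al_1)-k(\al_2),& m&=m_n(\al_1)-m_n(\al_2),\\
\xi'&=k(\al_3)-k(\al_2),& m'&=m_n(\al_3)-m_n(\al_2).
\end{align*}
The term carries the factor $e^{2i\mu s\Phi_n}$, where
\[ \Phi_n=R_n^2\,m\cdot m'+\xi\cdot\iota_nm'+\xi'\cdot\iota_nm+\xi\cdot\xi'+o(1).\]
If $|\Phi_n|\to\infty$, its time integral tends to zero uniformly in $t$ by the Riemann--Lebesgue lemma.
The two middle terms of $\Phi_n$ are $o(R_n^2)$, and $m\cdot m'$ is a polynomial in $n$ with integer coefficients.
Hence $|\Phi_n|\to\infty$ unless this polynomial vanishes identically, which we now assume.
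There are three cases.

\emph{(i) All three indices are old.}
These triples give $\Sc{N}(s,c)$.

\emph{(ii) Some index is new, and some index belongs to $\Sc{L}\setminus\{k_*\}$.}
Suppose that $\al_2$ is new.
Then $\al_1,\al_3$ are not both old, for otherwise $m=m'\ne0$.
Up to symmetry, we thus have $\xi\ne0$, $\xi'=0$ and $m'\ne0$.
Suppose next that $\al_2$ and one other index, say $\al_1$, are old.
Then $\xi\ne0$, $m=0$ and $m'\ne0$.
Finally, if only $\al_2$ is old, then $\xi=\xi'\ne0$, and $m+m'\ne0$ because $m,m'$ are nonzero and orthogonal.
In each situation, Lemma~\ref{lem:lattice} gives $|\Phi_n|\to\infty$.

\emph{(iii) All three indices belong to $(\Z\cup\{*\})^2$.}
Then $\xi=\xi'=0$ and $\Phi_n\to0$.
The two coordinates contribute $P_1(n)$ and $P_2(n^3)$ to $m\cdot m'$, where $P_1,P_2$ are polynomials of degree at most two.
So $P_1$ and $P_2$ are opposite constants.
If they are nonzero, all the labels are integers, and the triple spans a rectangle in $\Z^2$ which is not parallel to the axes.
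If they vanish, then
\[ \al_2=(a',b'),\qquad\{\al_1,\al_3\}=\{(a,b'),(a',b)\}\]
with labels $a\ne a'$, $b\ne b'$ in $\Z\cup\{*\}$.
Conversely, all these triples have $m\cdot m'=0$, and in both cases $\pi_n\al_1-\pi_n\al_2+\pi_n\al_3$ is the image under $\pi_n$ of the fourth vertex.
Sorting the terms according to the position of the labels $*$, we obtain exactly the off-diagonal terms of $\Sc{B}(c_{k_*},W)$ and, at the vertex $(*,*)$, the term $G(W)$.
This proves \eqref{avg}.

Take $\tilde\phi=\Pi_nV^0$ and $\tilde k=\pi_n\al$.
By \eqref{avg} and Gronwall's inequality, $\tilde c$ exists on $[0,T]$ for large $n$, and $\tilde c-\Pi_nV\to0$ in $C([0,T];\ell^1)$, uniformly in $w$.
It is therefore enough to verify \eqref{emb1} and \eqref{emb2} for $\Pi_nV$ in the limit $n\to\infty$.
By compactness we may again take $V$ finitely supported.
Then \eqref{emb1} and the $L^2$ part of \eqref{emb2} follow from the injectivity of $\pi_n$.
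For the $L^4$ part, expand the fourth power of the norm for $f$, $g$ and $F$ separately.
By Lemma~\ref{lem:lattice}, integration in $x$ selects parallelograms of indices, and integration in $t$ leaves only the rectangles in the limit.
The three limits are thus at most $2\int\|f\|^4dt$, $2\int\|g\|^4dt$ and $\int\langle\Sc{T}(F),F\rangle dt$.
\end{proof}

\section{A chain of amplifiers}\label{sec:chain}

We choose, in this order, a small constant $\eta\in(0,1/10)$, a constant $\te\in(0,\eta)$ which is small in terms of $\eta$, and a large integer $J$.
Implicit constants do not depend on these choices.
With $C_0$ from Proposition~\ref{prop:amp}, put
\[ A=10/\te,\qquad K=(A-1)/\te,\qquad B=(C_0+4)K,\]
and for $j\ge J$,
\begin{gather*}
\la_j=(1-2\te)^{-j},\qquad\ka_j=\la_j^{-A},\qquad\si_j=\la_j^{-B},\\
\de_j=\la_j^{-3}\si_j,\qquad T_j=K\la_j^{-1}\log\la_j.
\end{gather*}
Then $\si_{j+1}\le\si_j/2$ and $e^{C_0\la_jT_j}\le1/\si_j$.
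For large $J$, the times $T_j$ decrease and $T_J\le T$.
The ratios of consecutive terms of $\la_j$, $\ka_j$, $\si_j$ depend only on $\te$.
We shall often absorb such constants into a positive power of $\la_j$ by increasing $J$.

Let $n\ge J$, and let $\zeta\in\C$ satisfy $|\zeta|=\ka_n\si_n$.
A \emph{chain with seed $\zeta$} is a family of continuous functions $z_j,G_j$ on $[0,T]$, $J\le j\le n$, with two properties.
First,
\begin{equation}\label{chain}
|z_j|\le\si_j,\qquad z_j(t)=p_j(t)+\int_0^t(G_j-\ka_jz_{j-1})\,ds+O(\si_j^3),
\end{equation}
where
\[ z_{J-1}:=0,\qquad p_n:=\zeta,\qquad p_j(t):=\ka_{j+1}\int_0^tz_{j+1}\,ds\quad(j<n).\]
Second, with $(\la,\si,z,G)=(\la_j,\si_j,z_j,G_j)$, the bound \eqref{amp1} holds on $[0,T]$, and \eqref{amp2}, \eqref{amp3} hold on $[0,T_j]$.
Any fixed absolute constants are allowed in these estimates.

Let $\nu_j$ be as in \eqref{XY}, and define
\begin{equation}\label{beta}
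P_j:=\int_0^{T_j}e^{-\nu_jt}p_j(t)\,dt,\qquad\be_j:=2\la_j^{-4}\nu_j^{-1}P_j.
\end{equation}

\begin{prop}\label{prop:chain}
For suitable $\eta,\te$, all large $J$ and all $n\ge J$, the following holds.
Suppose that a chain is given for every $\zeta$ on the circle $|\zeta|=\ka_n\si_n$, and that each $z_j\in C([0,T])$ depends continuously on $\zeta$.
Then for $J\le j\le n$ we have $|\be_j|\ge\eta\de_j\la_j^{-K}$, and the loop $\zeta\mapsto\be_j$ has winding number one about the origin.
\end{prop}

The point is that the lower bound does not depend on $n$.
We begin by estimating the feedback from the stages with smaller indices.

\begin{lem}\label{lem:quiet}
Let $J<j\le n$, $\tau\le T_j$ and $M\ge0$.
If $|z_j(t)|\le Me^{(1-\te)\la_jt}$ on $[0,\tau]$, then on this interval
\[ |z_{j-1}(t)|\le Me^{(1-\te)\la_jt}+\la_{j-1}^{2K}\si_{j-1}^2.\]
\end{lem}

\begin{proof}
For $J\le i\le j$ put $M_i(t)=Me^{(1-\te)\la_jt}+\sum_{l=i}^{j-1}\si_l^2e^{2\la_lt}$.
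Let $i<j$.
Every exponent in $M_i$ is at least $\la_i+1$, so
\[ \int_0^te^{\la_i(t-s)}M_i(s)\,ds\le M_i(t),\qquad\int_0^tM_i(s)\,ds\le M_i(t)/\la_i.\]
Also $M_{i+1}\le M_i$, $\si_i^2\le M_i$, and $\ka_iM_{i-1}\le M_i$ if $i>J$.
Let $Q$ be the maximum of $|z_i(t)|/M_i(t)$ over $J\le i<j$ and $t\le\tau$.
From \eqref{chain} and \eqref{amp2} we get $Q\lec(Q+1)/\la_J$.
Hence $Q\le1$, and the case $i=j-1$ gives the claim.
\end{proof}

If $\be_j\ne0$, define $t_j$ and $E_j$ by
\[ |\be_j|e^{\la_jt_j}=\eta\de_j,\qquad E_j(t):=\eta\de_je^{(1-\te)\la_j(t-t_j)}.\]
We say that stage $j$ is \emph{triggered} if $\be_j\ne0$ and
\begin{gather}
\int_0^{T_j}e^{-\la_jt}|p_j|\,dt+\la_j^{-1}\sup_{t\le T_j}e^{-\la_jt}|p_j|\le50|P_j|,\label{trig1}\\
\la_j\le e^{\la_jt_j}\le\la_j^K.\label{trig2}
\end{gather}
In particular, $0<t_j\le T_j$ in this case.

\begin{lem}\label{lem:fire}
If stage $j$ is triggered, then $|z_j(t)-\be_je^{\nu_jt}|\le\frac1{100}E_j(t)$ on $[0,t_j]$.
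\end{lem}

\begin{proof}
We omit the index $j$ where possible, and put $x(t)=|\be|e^{\la t}$.
On $[0,t_j]$ we have $x\le\eta\de$ and
\begin{equation}\label{xE}
x\le E=x^{1-\te}(\eta\de)^\te\le\la^{\te K}x=\la^{A-1}x.
\end{equation}
Since $\ka\si=\la^{3-A}\de$ and $A\te=10$, it follows that
\begin{equation}\label{interp}
\min\{\la^6x,\ka\si\}\le(\la^6x)^{1-\te}(\la^{3-A}\de)^\te\le\la^{-3}E.
\end{equation}
By \eqref{trig2}, $|\be|\ge\eta\la^{-B-K-3}$.
As $B>3K+3$, both $\si^2$ and $\la_{j-1}^{2K}\si_{j-1}^2$ are at most $|\be|$.
Moreover, \eqref{chain}, \eqref{beta} and \eqref{trig1} give
\begin{equation}\label{pbound}
|P|e^{\la t}\sim\la^5x,\qquad|p|\lec\la^6x,\qquad|p|\le\ka\si,\qquad|\be|\le\ka\si.
\end{equation}

Write $z=p+y$, so that $y(0)=O(\si^3)$.
Let $[0,\tau]\subset[0,t_j]$ be the maximal interval on which $|y|\le\la x$.
There $|z|\le2\la E$ by \eqref{xE}--\eqref{pbound}.
Lemma~\ref{lem:quiet} and \eqref{xE} yield
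\begin{equation}\label{back}
\ka|z_{j-1}|\le2\ka\la E+|\be|\le3x,
\end{equation}
which is trivial if $j=J$.
By \eqref{trig1}, $Y\le50|P|e^{\la t}+\la x\lec\la^5x$, so $|G|\lec\la x$ by \eqref{amp2}.
Now \eqref{chain} gives $|y|\lec x$.
Thus $\tau=t_j$, and all these bounds hold on $[0,t_j]$.

Next,
\[ X(t)=Pe^{\nu t}-\int_t^{T_j}e^{\nu(t-s)}p\,ds+\int_0^te^{\nu(t-s)}y\,ds=Pe^{\nu t}+O(\ka\si+x),\]
while $\la^{-6}\si^{-1}Y^2\lec\la x^2/\de\le\eta\la x$.
Hence \eqref{amp3} gives
\[ G=\nu\be e^{\nu t}+O(\ka\si+\eta\la x).\]
Inserting this in \eqref{chain} and using \eqref{pbound} and \eqref{back}, we find $|z-\be e^{\nu t}|\lec\ka\si+\eta x$.
We also know that $|z-\be e^{\nu t}|\lec\la^6x$.
By \eqref{interp}, $|z-\be e^{\nu t}|\lec(\eta+\la^{-3})E$.
It remains to fix $\eta$ small.
\end{proof}

After time $t_j$ we have only crude information on stage $j$.
This is enough, because $\nu_{j-1}$ is so close to $\nu_j$ that the signal received by stage $j-1$ before $t_j$ outweighs everything received later.

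\begin{lem}\label{lem:relay}
Let $J\le j<n$.
If stage $j+1$ is triggered, then so is stage $j$, and
\begin{equation}\label{relay}
\Big|\frac{P_j}{\ka_{j+1}Q_j}-1\Big|\le\frac14,\qquad\text{where}\quad Q_j:=\frac{\be_{j+1}e^{(\nu_{j+1}-\nu_j)t_{j+1}}}{\nu_{j+1}(\nu_{j+1}-\nu_j)}.
\end{equation}
\end{lem}

\begin{proof}
We omit the index $j$ and write $+$ for $j+1$, so that $\la=(1-2\te)\la_+$.
Here $o(1)$ refers to $J\to\infty$ and is uniform in $j,n,\zeta$.
Put
\[ \tau=t_+,\qquad q(t)=\int_0^tz_+\,ds=p(t)/\ka_+,\qquad D=\frac{\eta\de_+e^{-\la\tau}}{\te\la_+^2}.\]
Since $|\nu_+|=(\sqrt5+o(1))\la_+$ and $|\nu_+-\nu|=(2\sqrt5+o(1))\te\la_+$, we have
\begin{equation}\label{Qsize}
|Q|=(1+o(1))D/10.
\end{equation}

Consider first $t\le\tau$.
By \eqref{trig2}, $|\be_+|\le\la_+^{-\te}E_+(t)$.
Integrating the estimate of Lemma~\ref{lem:fire}, we obtain
\[ \Big|q(t)-\frac{\be_+}{\nu_+}e^{\nu_+t}\Big|\le\frac{E_+(t)}{80\la_+},\qquad|q(t)|\le\frac{E_+(t)}{\la_+}.\]
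Now $\la_+^{-1}\int_0^\tau e^{-\la t}E_+\,dt\le D$, and $|e^{-(\nu_+-\nu)\tau}|\le\la_+^{-2\te}$ by \eqref{trig2}.
Therefore
\begin{equation}\label{early}
\begin{gathered}
\Big|\int_0^\tau e^{-\nu t}q\,dt-Q\Big|\le\Big(\frac1{80}+o(1)\Big)D,\\
\int_0^\tau e^{-\la t}|q|\,dt+\la^{-1}\sup_{t\le\tau}e^{-\la t}|q|\le2D.
\end{gathered}
\end{equation}

Consider next $\tau\le t\le T_j$.
We have $|z_+(\tau)|\le\de_+$ and $|q(\tau)|\le\de_+/\la$.
By \eqref{chain} and \eqref{amp1}, each of $\dot p_+$, $G_+$ and $\ka_+z_j$ is $O(\la\de_+)$.
Hence $|z_+(t)|\lec\de_+(1+\la(t-\tau))$ and $|q(t)|\lec\de_+\la^{-1}(1+\la(t-\tau))^2$.
Thus
\begin{equation}\label{late}
\int_\tau^{T_j}e^{-\la t}|q|\,dt+\la^{-1}\sup_{\tau\le t\le T_j}e^{-\la t}|q|\lec\de_+\la^{-2}e^{-\la\tau}\lec\frac\te\eta D.
\end{equation}
We fix $\te$ so small that the left side of \eqref{late} is at most $D/160$.
Then $|P/\ka_+-Q|\le D/50$.
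Together with \eqref{Qsize}, this proves \eqref{relay} and $D/14\le|P|/\ka_+\le D$.
Condition \eqref{trig1} now follows from \eqref{early} and \eqref{late}.

Finally, $|\be|\sim\la^{-5}\ka_+D$, so that $e^{\la t_j}=\eta\de/|\be|\sim_\te\la^{A+7}e^{\la\tau}$.
By \eqref{trig2} for stage $j+1$,
\[ 1\le e^{\la\tau}\le\la_+^{(1-2\te)K}=\la_+^{K-2A+2}.\]
Since $A\ge100$, we obtain \eqref{trig2} for stage $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
We have $P_n=\zeta(1-e^{-\nu_nT_n})/\nu_n$, and hence $e^{\la_nt_n}\sim\eta\la_n^{A+3}$.
So stage $n$ is triggered, and $\be_n$ has winding number one.
By Lemma~\ref{lem:relay} all stages are triggered, and \eqref{trig2} gives the lower bound.
The quantities $\be_j$ and $t_j$ are continuous in $\zeta$.
The loop $e^{(\nu_{j+1}-\nu_j)t_{j+1}}$ has a continuous logarithm, so \eqref{relay} shows that $\be_j$ and $\be_{j+1}$ have the same winding number.
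\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We keep the parameters of Section~\ref{sec:chain}.
Let $\phi_{J-1}$ be the sequence of Fourier coefficients of $v(0)$, and let $k_{J-1}=0$.
Then $c[\phi_{J-1},k_{J-1},0]$ exists on $[0,T]$ and corresponds to $v$ under \eqref{gauge}.

\emph{Step 1: construction of the data.}
For $j\ge J$ we construct rapidly decreasing $\phi_j',\phi_j$ and a frequency $k_j\in\Sc{L}$ with the following properties.
\begin{itemize}
\item[(a$_j$)] For $w\in\Sc{W}(\si_j/4)$, the solution $c=c[\phi_j',k_j,w]$ exists on $[0,T]$, and $|c_{k_j}|\le\si_j/2$.
\item[(b$_j$)] For $w\in\Sc{W}(\si_j/8)$, the solution $c=c[\phi_j,k_j,w]$ exists on $[0,T]$, and $|c_{k_j}|\le3\si_j/4$.
\end{itemize}

We first attach a link.
Consider \eqref{coupled} with $k_*=k_{j-1}$, $\al=(0,*)$, $w\in\Sc{W}(\si_j/4)$ and $V^0=(\phi_{j-1},W^0)$.
Here $W^0$ is taken from Lemma~\ref{lem:link}, with $\ka=\ka_j$ if $j>J$ and $\ka=0$ if $j=J$.
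For $j=J$ the two components do not interact, and the solution exists on $[0,T]$.
Let $j>J$.
On an interval $[0,\tau]$ where the solution exists and $|c_{k_{j-1}}|\le\si_{j-1}$, Lemma~\ref{lem:link} applies with $\si=\si_j$.
It bounds $W$ and gives $|G|\le\si_{j-1}/8$.
On this interval $c$ coincides with $c[\phi_{j-1},k_{j-1},\int_0^tG]$, where $G$ is extended by zero.
By (b$_{j-1}$) and compactness, $c$ is bounded in $\ell^1$ independently of $\tau$, and $|c_{k_{j-1}}|\le3\si_{j-1}/4$.
By continuity, the solution exists on $[0,T]$ with these bounds.
Proposition~\ref{prop:embed}, with $\e=\si_j^3$ and $\Sc{E}=\{k_{J-1},\dots,k_{j-1}\}$, now provides $\phi_j'$ and $k_j$.
Property (a$_j$) follows from $|f_0|\le\si_j/3$.

We then attach an amplifier.
Consider \eqref{coupled} with $k_*=\al=k_j$, $w\in\Sc{W}(\si_j/8)$ and $V^0=(\phi_j',W^0)$, where $W^0$ is taken from Proposition~\ref{prop:amp} with $\la=\la_j$, $\si=\si_j$.
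As long as $|c_{k_j}|\le\si_j$, we have $|G|\le\si_j/8$ by \eqref{amp1}, and $c=c[\phi_j',k_j,w+\int_0^tG]$.
By (a$_j$) and the same continuity argument, the solution exists on $[0,T]$ with $|c_{k_j}|\le\si_j/2$.
Proposition~\ref{prop:embed}, with $\e=\si_j^3$ and $\Sc{E}=\{k_{J-1},\dots,k_j\}$, provides $\phi_j$ satisfying (b$_j$).

\emph{Step 2: the solutions form a chain.}
Let $n\ge J$ and $|\zeta|=\ka_n\si_n$.
The solution $c^{n,\zeta}:=c[\phi_n,k_n,\zeta]$ is unforced, so it corresponds under \eqref{gauge} to a smooth solution $u^{n,\zeta}$ of NLS on $[0,T]$.
The functions
\[ z_j:=c^{n,\zeta}_{k_j}\qquad(J\le j\le n)\]
depend continuously on $\zeta$.
To see that they form a chain, we retrace Step~1, starting from $w_n=\zeta$.
Given $w_j\in\Sc{W}(\si_j/8)$, solve the $j$-th amplifier system with $w=w_j$, call its output $G_j$, and put
\[ w_j'=w_j+\int_0^tG_j\,ds\in\Sc{W}(\si_j/4).\]
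Then solve the $j$-th link system with $w=w_j'$, call its $f_0$ component $y_j$, and let $w_{j-1}$ be the time integral of its output.
Thus $w_{j-1}\in\Sc{W}(\si_{j-1}/8)$ if $j>J$, and $w_{J-1}=0$.
Write
\[ c^{(j)}=c[\phi_j,k_j,w_j],\qquad d^{(j)}=c[\phi_j',k_j,w_j'].\]
The $c$ components of the two systems are $d^{(j)}$ and $c^{(j-1)}$.
Hence \eqref{emb1} and \eqref{emb2} apply to $(\tilde c,c)=(c^{(j)},d^{(j)})$ and to $(\tilde c,c)=(d^{(j)},c^{(j-1)})$.

Summing the errors in \eqref{emb1}, and using $\sum_{i\ge j}\si_i^3\le2\si_j^3$, we find
\[ d^{(j)}_{k_j}=z_j+O(\si_j^3),\qquad y_j=z_j+O(\si_j^3),\qquad c^{(j-1)}_{k_{j-1}}=z_{j-1}+O(\si_j^3),\]
the last for $j>J$.
In particular $|z_j|\le\si_j$.
The first identity in \eqref{link} gives $w_j=p_j+O(\si_j^3)$, and the second then gives \eqref{chain}.
The function $G_j$ satisfies \eqref{amp1}--\eqref{amp3} with input $d^{(j)}_{k_j}$.
Replacing this input by $z_j$ changes $X$ and $Y$ on $[0,T_j]$ by $O(\si_j^3e^{\la_jT_j})=O(\si_j^2)$, so the estimates remain valid.
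All constants here are absolute.
Therefore Proposition~\ref{prop:chain} applies.

\emph{Step 3: passage to the limit.}
By \eqref{emb2}, \eqref{amp0} and Lemma~\ref{lem:link},
\begin{equation}\label{tail}
\|Uc^{n,\zeta}-Uc^{(j)}\|_{S_T}\lec\sum_{i>j}\la_i^{-1}\qquad(J-1\le j\le n).
\end{equation}
For fixed $j\ge J$, the functions $Uc[\phi_j,k_j,w]$ with $w\in\Sc{W}(\si_j/8)$ form a compact subset of $S_T$.
It follows from \eqref{tail} that the set of all $Uc^{n,\zeta}$ is totally bounded.
Hence the set of all $u^{n,\zeta}$ is relatively compact in $S_T$.

Taking $w=0$ and $t=0$ in \eqref{emb2}, we also get $\|\phi_j-\phi_{j-1}\|\lec\la_j^{-1}$.
So the data $\phi_n+\zeta\ee_{k_n}$ converge in $\ell^2$, uniformly in $\zeta$, to the Fourier coefficients of a single function $u_0\in L^2$.
Let $\Sc{U}$ be the set of limits in $S_T$ of sequences $u^{n_l,\zeta_l}$ with $n_l\to\infty$.
By \eqref{gauge} and \eqref{tail} with $j=J-1$, we have $\|u-v\|_{S_T}<r$ for all $u\in\Sc{U}$ if $J$ is large.
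This proves (1).

To prove (2), fix $j\ge J$ with $T_j\le\tau$, and let $\theta\in[0,2\pi)$.
By Proposition~\ref{prop:chain}, for every $n>j$ there is a seed $\zeta_n$ for which
\begin{equation}\label{phase}
\arg\be_j=\theta,\qquad|\be_j|\ge\eta\de_j\la_j^{-K}.
\end{equation}
A subsequence of $u^{n,\zeta_n}$ converges to some $u^\theta\in\Sc{U}$.
Along it, $z_{j+1}$ converges uniformly to
\[ e^{it(2\|u_0\|_{L^2}^2+\mu|k_{j+1}|^2)}\,\widehat{u^\theta}(t,k_{j+1}).\]
By \eqref{beta}, $\be_j$ is a continuous linear functional of $z_{j+1}|_{[0,T_j]}$ which does not depend on $n$.
So \eqref{phase} persists in the limit, and $\theta$ is determined by the restriction of $u^\theta$ to $[0,\tau]$.
These restrictions are therefore distinct for distinct $\theta$.
Since $S_T$ is separable, (2) follows.
\qed

\section{The case of general tori}\label{sec:tori}

We finally prove Theorem~\ref{thm:tori}.
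Theorem~\ref{thm:HK} was applied only on the auxiliary lattice $\Z^2$ of Section~\ref{sec:res}, and the assumption $\Sc{L}=\Z^2$ was used only in the proof of Lemma~\ref{lem:lattice}.
It is thus enough to prove that lemma under \eqref{dc}.

Let $d$ be the least length of a nonzero vector of $\Sc{L}$, and put $\rho=d^2/2$.
For $0<\e<d^2/4$, choose nonzero $e,e'\in\Sc{L}$ with $\big||e|^2-|e'|^2\big|+|e\cdot e'|\le\e$.
The map $\iota_0(a,b)=ae+be'$ satisfies
\begin{equation}\label{conf}
\big|\iota_0m\cdot\iota_0m'-|e|^2\,m\cdot m'\big|\le2\e|m||m'|.
\end{equation}
For nonzero $\xi\in\Sc{L}$ and $m\in\Z^2$, put $s=\xi\cdot\iota_0m$ and $s'=\xi\cdot\iota_0(m^\perp)$.
The Gram matrix of $e,e'$ has least eigenvalue at least $d^2/2$, so
\begin{equation}\label{ss}
s^2+s'^2=|m|^2\big((\xi\cdot e)^2+(\xi\cdot e')^2\big)\ge\rho^2.
\end{equation}
Let $H$ be an integer larger than the number of such pairs $(\xi,m)$ with $|\xi|,|m|\le N$.
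For each pair, at most one $q\in\{1,\dots,H\}$ satisfies $|qs+s'|\le\rho/(6H)$.
Indeed, two such values would give $|s|\le\rho/(3H)$ and $|s'|\le\rho/2$, contradicting \eqref{ss}.
Hence there is $q\le H$ with $|qs+s'|>\rho/(6H)$ for all these pairs.

Fix an integer $Q\ge\max\{6HN/\rho,\,N^2/d\}$, and define
\[ \iota m:=Q\,\iota_0(qm+m^\perp),\qquad R:=Q|e|\sqrt{q^2+1}.\]
Then $R\ge N^2$ and $|\xi\cdot\iota m|\ge N$ for the vectors in question.
By \eqref{conf},
\[ |\iota m\cdot\iota m'-R^2\,m\cdot m'|\le2\e Q^2(H^2+1)N^2.\]
As $H$ and $Q$ do not depend on $\e$, the right side is at most $1/N$ for small $\e$.
This proves Lemma~\ref{lem:lattice}.

For the torus $\R^2/(2\pi\Z\times2\pi\ga\Z)$ we have $\Sc{L}=\Z\times\ga^{-1}\Z$.
Taking $e=(q,0)$ and $e'=(0,p/\ga)$, we see that \eqref{dc} holds whenever
\[ \inf_{p,q\in\N}\big|q^2-p^2/\ga^2\big|=0.\]
This is the hypothesis of \cite[Theorem~1.4]{K}.
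It holds for rational $\ga$ and, as shown there by continued fractions, for almost every $\ga>0$.
\qed

\end{document}
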